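\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage{a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sm}{\mathsf m}
\newcommand{\sfs}{\mathsf s}
\newcommand{\al}{\alpha}
\newcommand{\dm}{\delta m}
\newcommand{\ev}{E_{\rm vac}}
\newcommand{\TF}{{\rm TF}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
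\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The Scott correction in many-body no-photon\\ quantum electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a large neutral molecule whose electrons are described by the quantized
Dirac field with its Coulomb self-interaction. No electron subspace is selected and
no mean-field approximation is made. The ultraviolet cutoff is a lattice, and
transverse photons are left out. We first take the infinite volume limit and then let
the nuclear charge $Z$ tend to infinity with $Z\al$ fixed. We prove that the energy
of the molecule, counted from that of the bare nuclei, is the sum of the renormalized
rest energy, the Thomas-Fermi energy and a Scott term, up to $o(Z^2)$ in atomic
units. For $Z\al<1$ the Scott term tends to that of the Furry picture when the
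lattice spacing and the nuclear radius go to zero. The proof rests on a
non-perturbative lower bound in terms of the exact energy of the interacting vacuum.
\end{abstract}

\medskip\noindent
{\it Running title:} Scott correction in no-photon QED

\section{Introduction and results}

We consider the quantized electron-positron field in the presence of $M$ static
nuclei, with Coulomb forces between all charges. The field lives on the periodic
lattice $\T=(\Z/L\Z)^3$. We set $\hbar=c=1$ and take the lattice spacing as the unit
of length, so that the continuum limit is the limit of small bare mass $m>0$.
Let $\nabla$ be the lattice gradient, which maps functions on sites to functions on
edges, and let $-\Delta=\nabla^*\nabla$. The free Dirac operator on $\ell^2(\T;\C^4)$ is
Wilson's \cite{Wi},
\be
D=\begin{pmatrix}\sm&\sfs\\ \sfs&-\sm\end{pmatrix},\qquad
\sfs=\sum_{j=1}^3\sigma_j\sin p_j,\qquad \sm=m-\tfrac12\Delta,
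\ee
with the Pauli matrices $\sigma_j$. Its modulus $E=|D|$ is a scalar multiplier, and
\be\label{disp}
E(p)=m+\frac{p^2}{2m_*}+O(|p|^4),\qquad
-c\Delta\le E-m\le\frac{-\Delta}{2m_*},\qquad m_*:=\frac m{1+m}.
\ee
Let $\psi_x$ be the four-component annihilation operators on the fermionic Fock
space over $\ell^2(\T;\C^4)$. The charge density and the total charge are
$$
\rho_x=\psi_x^*\psi_x-2,\qquad \rho(f)=\sum_xf(x)\rho_x,\qquad Q=\rho(1).
$$
The Coulomb kernel is $v=4\pi(-\Delta)^{-1}$, taken to be zero on constants, and
$\cD(f)=\frac12\sum v(x-y)f_xf_y$. The nuclei have charges $Z_k$, positions
$R_k\in\Z^3$ and a common shape $\eta$, a finitely supported probability
distribution on $\Z^3$. The Hamiltonian is
\be\label{H}
H=\psi^*D\psi+\al\cD(\rho-\nu),\qquad \nu=\sum_{k=1}^MZ_k\,\eta(\cdot-R_k),
\ee
where $\al$ is the fine structure constant. This is the lattice version of the
no-photon QED Hamiltonian of \cite{HLS}. We write $E_L(N)$ for its lowest
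eigenvalue in the sector $Q=N$.

We are interested in the following regime. The total charge $Z=\sum Z_k$ is an
integer tending to infinity, while $m$, $\eta$, $z_k=Z_k/Z>0$ and $\kappa=Z\al$ are fixed.
We put $\kappa_k=Z_k\al$. The rescaled positions $r_k=m_*\al Z^{1/3}R_k$
stay bounded and their mutual distances stay bounded below.
The atomic unit of energy is $m_*\al^2$. Hence an error $o(1)$ in our units
is an error $o(Z^2)$ in atomic units.

\medskip

For the {\it non-relativistic molecule} the leading term of the energy is given by
Thomas-Fermi theory \cite{LS}. The next term is the Scott correction, established in
\cite{H,SW} for atoms and in \cite{IS,SS} for molecules. We state the result in our units.
A superscript $c$ marks objects on $\R^3$. Thus $\cD^c$ is the usual Coulomb
energy, $V^c_k=\kappa_k|x-R_k|^{-1}$, $V^c=\sum V_k^c$, and $h^c=p^2/(2m_*)$ acts on $L^2(\R^3;\C^2)$.
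Let $\rho^\TF$ be the neutral Thomas-Fermi density and $W^\TF=V^c-\al\rho^\TF*|x|^{-1}$.
Let $E^\TF({\bf z},{\bf r})$ be the Thomas-Fermi energy in atomic units, without the nuclear
repulsion. We write $[t]_-=\min\{t,0\}$.

\begin{theorem}[Non-relativistic Scott correction \cite{IS,SS}]\label{thm:NR}
The ground state energy of
$\sum_j(h^c-V^c)_j+\sum_{i<j}\al|x_i-x_j|^{-1}$ on $\bigwedge^ZL^2(\R^3;\C^2)$
and the number $\tr[h^c-W^\TF]_--\al\cD^c(\rho^\TF)$ are both equal to $E^{\rm S}+o(1)$, where
$$
E^{\rm S}:=m_*\al^2\Big(Z^{7/3}E^\TF({\bf z},{\bf r})+\frac12\sum_kZ_k^2\Big).
$$
\end{theorem}

In {\it relativistic models with a fixed number of electrons} the Scott term depends on
$\kappa_k$, and it also depends on the model. It was found in \cite{SSS,FSW1} for the kinetic energy
$\sqrt{p^2+m^2}$, and Erd\H os, Fournais and Solovej \cite{EFS} showed that a
self-generated magnetic field does not change it. Models based on the Dirac operator
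require the choice of an electron subspace \cite{Su,Mi}. The positive subspace of the
free operator gives a second Scott function \cite{FSW2}. That of the Dirac-Coulomb
operator, the Furry picture, gives a third one \cite{HS}. The latter agrees with
Schwinger's prediction \cite{Sch} and also arises in reduced Dirac-Fock theory \cite{FLT}.

All these models are substitutes for a {\it field theory}, in which there is nothing to choose.
Atoms in the presence of a polarizable Dirac sea have been studied in the
Hartree-Fock approximation, see \cite{HLS}. We know of no result on heavy atoms for the
many-body Hamiltonian itself, even to Thomas-Fermi order. Its vacuum is a
correlated state whose energy is proportional to $L^3$ and is not known explicitly. Two questions arise.
\begin{enumerate}
\item (Existence of the expansion) After the vacuum is subtracted, does the energy have a
Thomas-Fermi term and a Scott term in infinite volume?
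\item (Selection of the model) Which Scott function does the field theory produce?
\end{enumerate}

To answer them we need two quantities. The first is the coefficient of the
first order mass shift (compare \cite{LSi}),
\be
\dm:=\frac12\int_{[-\pi,\pi]^3}\widehat v(p)\,\frac{\sm(p)}{E(p)}\,\frac{dp}{(2\pi)^3}>0 .
\ee
For the second, let $V_\kappa=\kappa\,v\eta$ on $\Z^3$. For $0\le\mu<m$ let $q(\mu)$ be
the number of eigenvalues larger than one of the compact operator
$V_\kappa^{1/2}(D-\mu)^{-1}V_\kappa^{1/2}$, and let $\lambda_j=\inf\{\mu:q(\mu)\ge j\}$.
By the Birman-Schwinger principle the $\lambda_j$ are the eigenvalues of $D-V_\kappa$ in $(0,m)$,
preceded by one zero for each level that has reached zero while the coupling was
increased to $\kappa$. With the eigenvalues $\lambda^{\rm S}_j$ of $h^c-\kappa/|x|$ in increasing order, set
\be\label{s}
s(\kappa):=\sum_{j=1}^\infty\big(\lambda_j-m-\lambda_j^{\rm S}\big).
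\ee

\begin{theorem}[Scott correction in no-photon QED]\label{thm:main}
For all $m>0$ and $\kappa>0$ the series \eqref{s} converges absolutely, and
\be\label{main}
\lim_{Z\to\infty}\ \limsup_{L\to\infty}\Big|E_L(Z)-\min_NE_L(N)-Z(m+\al\,\dm)-E^{\rm S}
-\sum_{k=1}^Ms(\kappa_k)\Big|=0 .
\ee
If $\lambda_1>0$ for each nucleus, then $\min_NE_L(N)$ may be replaced by $E_L(0)$.
\end{theorem}

The subtracted term is the energy of the bare nuclei in the interacting vacuum. The
minimum over $N$ lets supercritical nuclei draw charge from the vacuum. The next theorem
removes the cutoff from the Scott term. Fix a radial probability density
$\eta_0\in C_0^\infty(\R^3)$. Let $\eta^{m,r_0}(x)$ be the integral of
$(m/r_0)^3\eta_0(my/r_0)$ over the unit cell centered at $x$. This describes a nucleus
whose radius is of the order of $r_0$ Compton wavelengths.

\begin{theorem}[The field theory selects the Furry picture]\label{thm:cont}
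For $0<\kappa<1$ and $\eta=\eta^{m,r_0}$,
$$
\lim_{r_0\to0}\lim_{m\to0}\frac{s(\kappa)}m
=\sum_{n=1}^\infty\sum_{\substack{k=-n\\k\ne0}}^{n-1}2|k|
\Bigg[\bigg(1+\frac{\kappa^2}{(n-|k|+\sqrt{k^2-\kappa^2})^2}\bigg)^{-1/2}-1+\frac{\kappa^2}{2n^2}\Bigg].
$$
\end{theorem}

The right side is the relativistic shift found in \cite{HS}. Three limitations should be noted.
The model has no transverse field, classical or quantized, so it does not include the magnetic
effects treated in \cite{EFS}. The cutoff is removed only after $Z\to\infty$. Finally,
$m+\al\,\dm$ is the explicit first order mass; we do not prove that it equals the exact
charge gap up to $o(\al)$.

\medskip

We now describe the new ingredients. The first is Theorem~\ref{thm:VW}. It bounds the
Hamiltonian with an arbitrary background charge from below by the exact vacuum energy plus
$m|Q|$. The idea of combining a positive fermion determinant with a propagator bound that
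holds in every field configuration comes from the mass inequalities of Weingarten \cite{We} and
Vafa and Witten \cite{VW}. That a background charge only contributes a phase is familiar
from the sine-Gordon representation, see \cite{FP}.

The second ingredient is a way to use this bound locally. With the Fock space localization of
\cite{DG,Le} we remove the particles near the molecule and record their positions.
They then act as a classical background for the rest of the system, to which
Theorem~\ref{thm:VW} applies. The removal destroys vacuum correlations whose energy
exceeds the Scott term. We therefore undo these correlations beforehand by a local
unitary, and restore them afterwards. The vacuum energy is never computed.

\section{Structure of the proof}

Throughout, $L\to\infty$ is taken first, and $o(1)$ refers to the subsequent limit
$\al\to0$. Constants do not depend on $L$ or $\al$. We use the parameters
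\be\label{param}
R=\al^{-0.72},\qquad r=\al^{-0.37},\qquad \varepsilon=\al R^{11/8}=\al^{0.01}.
\ee
Note that $|R_k|\le C\al^{-2/3}\ll R$. The Thomas-Fermi energy outside the radius $R$ is of
order $\al^{-5}R^{-7}=o(1)$. We set $d(x)=\min_k|x-R_k|$ and $\av d=1+d$.
The function $\theta_R$ is a smooth cutoff on the scale $R$, equal to one for $|x|\le R/4$ and to
zero for $|x|\ge R/2$, such that $(1-\theta_R^2)^{1/2}$ is smooth.

We use the following standard facts on random walks, see \cite{LL}. On $\Z^3$ one has
$0<v(x)=|x|^{-1}+O(|x|^{-3})$. The periodic kernel converges to it pointwise, and obeys
$|\nabla^iv(x)|\le C(1+|x|)^{-1-i}$ for $i=0,1$. The lazy walk $\Pi=1+\Delta/12$ has a non-negative kernel,
$0\le\Pi\le1$, and $\|\nabla^i\Pi^j\|_{\ell^1}\le C(1+j)^{-i/2}$ for $i\le2$. We put $V_k=\kappa_k\,v\eta(\cdot-R_k)$ and $V=\sum V_k$ on $\Z^3$, and $V_L=\al v\nu$ on $\T$.

\subsection{A lower bound by the vacuum energy}

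Let $f_j$ be finitely many real functions on $\T$, let $t_j\in\R$, and set
$$
K=\psi^*D\psi+\sum_j(\rho(f_j)-t_j)^2 .
$$
Let $K_0$ be the same operator with all $t_j=0$, and let $e_0$ be its lowest eigenvalue in the sector $Q=0$.
The next two results need no smallness assumption on the interaction. Their constants
depend only on $m$. They are proved in Section~\ref{sec:VW}.

\begin{theorem}[Vacuum inequality]\label{thm:VW}
If $\Phi$ is real and $\|\Phi\|_\infty\le m/2$, then
$$
K+\rho(\Phi)\ge e_0+(m-\|\Phi\|_\infty)|Q|-C\|\nabla\Phi\|_2^2 .
$$
\end{theorem}

\begin{corollary}\label{cor:field}
If $0\le w_j\le1$, then
$$
\sum_jw_j(\rho(f_j)-t_j)^2\le K-e_0-m|Q|+C\sum_jw_j\|\nabla f_j\|_2^2 .
$$
\end{corollary}

Every positive semidefinite quadratic form in $\rho$ is a sum of such squares. Thus
$E_L(N)\ge\ev+m|N|$, where $\ev$ is the value of $E_L(0)$ for $\nu=0$.

\subsection{Electrons and positrons}

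Let $\beta={\rm diag}(1,-1)=P_\uparrow-P_\downarrow$. The Foldy-Wouthuysen unitary
$\cU=(E+D\beta)(2E(E+\sm))^{-1/2}$ satisfies $\cU^*D\cU=\beta E$ and $\cU(0)=1$.
Its symbol is analytic, so its kernel decays exponentially. Write $\psi=\cU\varphi$ and $\varphi_x=(a_x,b_x^*)$,
where $a_x$ and $b_x$ have two components each. We suppress the spin index, and
$c_x$ stands for any component of $a_x$ or $b_x$. The words ``particle'', ``empty'' and ``Wick
order'' refer to these operators. Set
$$
n_x=a_x^*a_x-b_x^*b_x,\qquad \cN_x=a_x^*a_x+b_x^*b_x,\qquad \cN=\sum_x\cN_x,\qquad H_0=a^*Ea+b^*Eb .
$$
Then $\psi^*D\psi=H_0+{\rm const}$ and $Q=\sum n_x$. By \eqref{disp}, $H_0-mQ$ is bounded above and below by multiples of
$$
\cK=\sum_e(\nabla a)_e^*(\nabla a)_e+\sum_xb_x^*b_x ,
$$
where $e$ runs over the edges.

We have $\rho(f)=\wick{\varphi^*\cU^*f\cU\varphi}$. In the kernel of
$\cU^*f\cU-f=\cU^*[f,\cU]$ we write the differences of $f$ as sums along paths. This gives
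\be\label{P}
\rho(f)=n(f)+\sum_e(\nabla f)_eP_e .
\ee
Here the $P_e$ are self-adjoint, translation covariant, Wick ordered quadratic polynomials. They commute with $Q$,
and their coefficients decay exponentially away from $e$. The coefficients of
$a_x^*a_y$ in $P_e$ add up to zero: as one sees by taking $f$ linear, their sum is the upper left
block of $i\partial_j\cU(0)$, and this matrix is off-diagonal. Therefore
\be\label{Pform}
P_e=B+B^*,\quad\text{where $B$ is a sum of terms } c^\#_xb_y\text{ and }c_x^\#(\nabla a)_{e'}
\ee
with exponentially decaying coefficients, and $c^\#$ means $c$ or $c^*$. In particular,
\be\label{Pbound}
|\av{\rho(f)-n(f)}|\le C\|\nabla f\|_2\av\cK^{1/2}.
\ee

If $\bar a$ is the average of $a_x$ over a box $\Lambda$ with sides comparable to $\ell$, then the Pauli principle
and the Poincar\'e inequality give
\be\label{box}
\|\bar a\|\le C\ell^{-3/2},\qquad
\sum_{x\in\Lambda}\|(a_x-\bar a)\Psi\|^2\le C\ell^2\sum_{e\subset\Lambda}\|(\nabla a)_e\Psi\|^2 .
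\ee
Hence for $1\le\ell\le t$ and $\delta>0$,
\be\label{LT}
\sum_{d(x)\le t}\av{\cN_x}\le C\frac{t^3}{\ell^3}+C\ell^2\av\cK,\qquad
\sum_{d(x)\le t}\frac{\av{\cN_x}}{\av d}\le\delta\av\cK+C_\delta t^{1/2}.
\ee
For the second bound use $\ell\sim(\delta2^j)^{1/2}$ in the shell $d\sim2^j$.
Only the terms of $\cK$ in $\{d\le Ct\}$ are needed in \eqref{LT}.

\subsection{Passage to a one-body problem}

With $j_0=\lceil R^{1/2}\rceil$ we split the Coulomb kernel into
$$
v_<=\frac\pi3\sum_{0\le j<j_0}\Pi^j,\qquad v_>=\Pi^{j_0}v,\qquad\text{and set}\quad \Gamma=\nabla v_>\nabla^* .
$$
Both parts are positive semidefinite, and $v_<+v_>-v$ is a constant of order $j_0L^{-3}$. The kernel $v_<$ is
non-negative, bounded and of range $j_0$. From the random walk bounds and by Fourier transformation,
\be\label{kernels}
\begin{gathered}
\|v_<\|_1\le CR^{1/2},\qquad \|\nabla v_<\|_1\le CR^{1/4},\qquad\|\nabla^2v_<\|_1\le C\log R,\\
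|v_>(x)|\le CR^{-1/4},\qquad \|\Gamma\|\le4\pi,\qquad |\Gamma_{ee'}|+|(\Gamma^2)_{ee'}|\le CR^{-3/4}.
\end{gathered}
\ee
Let $\cD_<$ and $\cD_>$ be the corresponding energies. For a real background $\zeta$ define
$$
\cH(\zeta)=\psi^*D\psi+\al\cD_<(\rho)+\al\cD_>(\rho-\zeta).
$$
A constant in the kernel has no effect when $Q=0$. So Theorem~\ref{thm:VW} gives
\be\label{VWH}
\cH(\zeta)\ge\ev+m|Q|\qquad\text{for every }\zeta .
\ee

For a potential $\Phi$ on $\Z^3$ let $\cF(\Phi)=\inf\av{H_0-\rho(\Phi)}$, the infimum being over states that are
empty outside a finite set. In terms of $\gamma(x,y)=\av{\wick{\varphi_y^*\varphi_x}}$,
\be\label{F}
\cF(\Phi)=\inf_{-P_\downarrow\le\gamma\le P_\uparrow}\tr[h_\Phi\gamma]\le0,\qquad h_\Phi=\beta E-\cU^*\Phi\cU,
\ee
with $\gamma$ finitely supported. We call a potential $W$ {\it admissible} if it is supported in $|x|\le R$ and
$|W|\le C\av d^{-1}$, $|\nabla W|\le C\av d^{-2}$. We call a possibly mixed state $\omega$ {\it admissible} if it
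has a definite charge, is empty outside $|x|\le R$, and satisfies
$\av{\cK+\al\cD(n)}_\omega\le CR^{1/2}$ and $\av\cN_\omega\le CZ$. Put
$$
\cE(\omega)=\av{H_0+\al\,\dm\,\cN-\rho(V)+\al\,\wick{\cD(n)}}_\omega .
$$

\begin{theorem}[Removal of the interacting vacuum]\label{thm:many}
{\rm(a)} If $W$ is admissible, $0\le\mu\le m$ and $0\le\epsilon\le\al\,\dm$, then for every $\zeta$
$$
\cH(\zeta)-\rho(W)-\mu Q\ge\ev+\cF(W+\mu-\epsilon)-o(1).
$$
{\rm(b)} If $\omega$ is admissible with charge $N$, then $E_L(N)\le\ev+\al\cD(\nu)+\cE(\omega)+o(1)$.
\end{theorem}

\begin{theorem}[One-body asymptotics]\label{thm:one}
Let $E_1=\sum_k\cF(V_k)$ and $E_2=E_1+Z\al\,\dm+E^{\rm S}+\sum_ks(\kappa_k)$.
\begin{itemize}
\item[\rm(a)] There is a function $U$, equal to $V$ for $|x|\ge R/2$, such that $W=V-\Pi^{j_0}U$ is admissible and
$\cF(W+m-\al\,\dm)-(8\pi\al)^{-1}\|\nabla U\|_2^2\ge E_2-o(1)$.
\item[\rm(b)] There is an admissible state of charge $Z$ with $\cE(\omega)\le Zm+E_2+o(1)$.
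\item[\rm(c)] We have $\cF\big((1-R^{-1/2})^{-1}\theta_RV\big)\ge E_1-o(1)$. There is an admissible state with
$\cE(\omega)\le E_1+o(1)$. Its charge is zero if $\lambda_1>0$ for each nucleus.
\end{itemize}
\end{theorem}

These are proved in Sections~\ref{sec:many} and~\ref{sec:Scott}. We show first that they imply the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The convergence of \eqref{s} is part of Lemma~\ref{lem:tail}. Put $E'=\ev+\al\cD(\nu)$. We claim that
\be\label{two}
E_L(Z)=E'+Zm+E_2+o(1),\qquad \min_NE_L(N)=E'+E_1+o(1).
\ee
The upper bounds follow from Theorem~\ref{thm:many}(b) and Theorem~\ref{thm:one}(b), (c).
Since $E_L(N)\ge\ev+m|N|$, only charges $|N|\le CZ$ matter for the minimum. In these sectors,
constants of order $L^{-3}$ in the potentials or in the kernel have no effect as $L\to\infty$.

For the first lower bound take $\zeta=\nu+(4\pi\al)^{-1}\Delta(V-U)$, which is finitely supported.
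Up to such constants,
$$
H=\cH(\zeta)-\rho(W)+\al\cD(\nu)-\al\cD_>(\zeta),
$$
and $\al\cD_>(\zeta)\le\al\cD(\zeta)\to(8\pi\al)^{-1}\|\nabla U\|_2^2$ as $L\to\infty$. Apply Theorem~\ref{thm:many}(a)
with $\mu=m$ and $\epsilon=\al\,\dm$, and then Theorem~\ref{thm:one}(a).

For the second one let $t=R^{-1/2}$ and write
$$
H-\al\cD(\nu)=(1-t)\Big[\cH(0)-\frac{\rho(\theta_RV)}{1-t}\Big]+t\Big[\cH(0)-\frac{\rho(V_L-\theta_RV)}t\Big].
$$
The first bracket is at least $\ev+E_1-o(1)$, by Theorem~\ref{thm:many}(a) with $\mu=\epsilon=0$ and Theorem~\ref{thm:one}(c).
The potential in the second bracket is $O(t)$ and its gradient is bounded in $\ell^2$. By
Theorem~\ref{thm:VW} this bracket is at least $\ev-C$. This proves \eqref{two}, and \eqref{main} follows by subtraction.
\end{proof}

\section{Proof of Theorem~\ref{thm:many}}\label{sec:many}

\subsection{Local quantities}

Let $w(x)=e^{-|x|/R}$, with the distance on $\T$. Let $\cK_w$ and $\cN_w$ be $\cK$ and $\cN$ with the weight $w$ inserted
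in the sums. The long range electric field is $F_e=(\nabla v_>(\rho-\zeta))_e$. All errors will be measured by
\be
\Theta=\Theta(\Psi,\zeta)=1+R^{-1/2}\av{\cK_w}_\Psi+R^{-9/4}\sum_ew(e)\av{F_e^2}_\Psi .
\ee
We write the estimates for vectors $\Psi$; they extend to mixed states by averaging.
By \eqref{box} with $\ell=R^{1/2}$,
\be\label{N}
\av{\cN_w}\le CR^{3/2}\Theta .
\ee

A Wick ordered polynomial of bounded degree has {\it size} $\lambda$ if, for each site $x$, the moduli of the
coefficients of the monomials involving $x$ add up to at most $C\lambda$. It has {\it local size} $\lambda$ if they
add up to at most $C\lambda w(x)$. All polynomials to which we apply these notions have coefficients that
decay exponentially once the diameter of the monomial exceeds $Cj_0\ll R$. Hence $w$ can be treated as a
constant on each monomial. The commutator of two even polynomials, of size $\lambda$ and of local size
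$\lambda'$, has local size $\lambda\lambda'$.

\begin{lemma}\label{lem:poly}
Let $X$ have local size $\lambda$, no constant term, and commute with $Q$. Then $|\av X|\le C\lambda R^\tau\Theta$, where
\begin{itemize}
\item[\rm(i)] $\tau=9/4$ in general;
\item[\rm(ii)] $\tau=7/4$ if $X$ is quadratic or contains only annihilation operators;
\item[\rm(iii)] $\tau=1$ if each monomial is quartic and contains both creation and annihilation operators.
\end{itemize}
\end{lemma}

\begin{proof}
The expectation of a monomial is bounded by $\|c_x\Psi\|$ for any of its factors $c_x^\#$. Since $\sum w\le CR^3$,
(i) follows from \eqref{N}. A monomial with annihilators only, or with creators only, contains a factor $b^\#$. Such monomials
contribute at most $C\lambda R^{3/2}\av{\cK_w}^{1/2}$. Monomials $c^*c$ contribute at most $C\lambda\av{\cN_w}$. This gives (ii).

In (iii), three creators or three annihilators have total charge $\pm1$ and so include a $b^\#$.
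These terms contribute at most $C\lambda\av{\cK_w}^{1/2}\av{\cN_w}^{1/2}$. Terms $c^*c^*cc$ are bounded by sums of $\|c_xc_y\Psi\|^2$. If one
factor is a $b$, we obtain $C\lambda\av{\cK_w}$. Otherwise we use \eqref{box} with $\ell=R^{1/4}$ and
$\|a_xa_y\Psi\|\le C\ell^{-3/2}\|a_y\Psi\|+\|(a_x-\bar a)\Psi\|$.
\end{proof}

Next we put the short range interaction in Wick order. By Wick's theorem and \eqref{P},
$$
\cD_<(\rho)={\rm const}+\wick{\psi^*\Sigma\psi}+\wick{\cD_<(n+\nabla^*P)},\qquad \Sigma(x)=\tfrac12v_<(x)\,(D/E)(x).
$$
The kernel $\Sigma$ decays exponentially. Its symbol at $p=0$ is $\dm'\beta$, where $\dm'=\dm+O(R^{-1/4})$ by \eqref{kernels}. Sorting the monomials we get
\be\label{wick}
\cD_<(\rho)={\rm const}+\dm'\cN+\wick{\cD_<(n)}+\cC+\cC^*+X_2+X_4 .
\ee
Here $\cC$ collects the monomials with annihilators only. They come from $\Sigma$ and from the $PP$ term, so $\cC$ has size $\log R$.
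The term $X_4$ is as in Lemma~\ref{lem:poly}(iii) and has size $R^{1/4}$. Finally $X_2=a^*\Sigma_aa+b^*\Sigma_bb$,
with exponentially decaying kernels and $\sum_x\Sigma_a(x)=0$.

\subsection{Removing the particles near the molecule}

Let $\chi,\bar\chi\ge0$ satisfy $\chi^2+\bar\chi^2=1$ and
$\chi^2+R^2|\nabla\chi|^2+R|\nabla\bar\chi|\le Cw$. We will take either $\chi^2=w/2$ or a smooth cutoff on the scale $R$.
Consider two anticommuting copies $c'$ and $c''$ of the field, called inner and outer. Let $\cY$ be the isometry into
the doubled Fock space that preserves the empty state and satisfies
$$
c'_x\cY=\chi(x)\cY c_x,\qquad c''_x\cY=\bar\chi(x)\cY c_x .
$$
Then $(n'_x+n''_x)\cY=\cY n_x$. For a Wick ordered polynomial, $\cY^*X(c'')\cY=\bar X:=X(\bar\chi c)$.
Expand in the occupation number basis of the inner copy,
$$
\cY\Psi=\sum_\iota\sqrt{p_\iota}\,|\iota\rangle\otimes\Psi_\iota,\qquad \|\Psi_\iota\|=1,\qquad \zeta_\iota:=\zeta-n^\iota ,
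$$
where $n^\iota$ is the value of $n'$ in $|\iota\rangle$. Expectations in the inner copy are denoted by $\av\cdot_{\rm in}$. Put
$\cI=\wick{\cD_<(n)}-\overline{\wick{\cD_<(n)}}$. Since $v_<\ge0$ and $\wick{n_xn_y}\ge-2(b_x^*b_x+b_y^*b_y)$,
\be\label{I}
\al\av\cI\ge-C\al R^{1/2}\av{\cK_w}\ge-C\varepsilon\Theta .
\ee

\begin{lemma}[Localization formula]\label{lem:loc}
We have
$$
\av{\cH(\zeta)}_\Psi=\sum_\iota p_\iota\av{\cH(\zeta_\iota)}_{\Psi_\iota}+\av{H_0+\al\,\dm\,\cN}_{\rm in}
+\al\av\cI_\Psi+2\al\,{\rm Re}\av{\cC-\bar\cC}_\Psi+O(\varepsilon\Theta).
$$
Moreover, $\bar\Theta=\sum p_\iota\Theta(\Psi_\iota,\zeta_\iota)$ satisfies $\bar\Theta\le C\Theta$ and
$\Theta\le C\bar\Theta+CR^{-1/2}\av{\cK_w}_\Psi$.
\end{lemma}

\begin{proof}
{\bf Step 1: Kinetic energy and short range interaction.}
The kernel of $E-\chi E\chi-\bar\chi E\bar\chi$ is
$\frac12E(x-y)[(\chi(x)-\chi(y))^2+(\bar\chi(x)-\bar\chi(y))^2]$. It contributes at most $CR^{-2}\av{\cN_w}\le CR^{-1/2}\Theta$.

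If $X$ has size $\lambda$, then $X-\bar X$ has local size $\lambda$. Thus $X_4$ contributes at most $C\al R^{5/4}\Theta$.
Replacing $\dm'$ by $\dm$ costs the same. In $X_2-\bar X_2$ we replace $1-\bar\chi(x)\bar\chi(y)$ by $\chi(x)^2$, at the cost of
$CR^{-1}\av{\cN_w}$. The $a$-part then equals $\sum\chi(x)^2a_x^*\Sigma_a(x-y)(a_y-a_x)$. Hence $X_2$ contributes at most
$C\al R\Theta$. All these errors are $O(\varepsilon\Theta)$.

\medskip\noindent
{\bf Step 2: Long range interaction.}
Let $X_e=P_e-\bar P_e$. It equals $\chi(e)^2P_e$ up to a polynomial with exponentially decaying coefficients of
order $w(e)/R$. By \eqref{Pform},
\be\label{B}
X_e=B_e+B_e^*,\qquad \sum_ew(e)^{-1}\|B_e\Psi\|^2\le C\av{\cK_w+R^{-2}\cN_w}\le CR^{1/2}\Theta ,
\ee
where $B_e$ is quadratic, commutes with $Q$, and has exponentially decaying coefficients of order $w(e)$. We have
$$
\sum_e\|(\Gamma B^*)_e\Psi\|^2=\sum_e\|(\Gamma B)_e\Psi\|^2+\sum_{e,e'}(\Gamma^2)_{ee'}\av{[B_e,B_{e'}^*]} .
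$$
With \eqref{kernels} and $\cN_w\le CR^3$ this gives
\be\label{GX}
\sum_e\|(\Gamma X)_e\Psi\|^2\le C\av{\cK_w}+CR^{9/4}.
\ee

The average $\sum p_\iota\av{\cD_>(\rho-\zeta_\iota)}_{\Psi_\iota}$ is the expectation in $\Psi$ of
$\cY^*\cD_>(n'+n''+\nabla^*P''-\zeta)\cY$. By Wick's theorem, $\cY^*P''_eP''_{e'}\cY=\bar P_e\bar P_{e'}+\cQ_{ee'}$. Here $\cQ_{ee'}$ has degree at most two, and its
coefficients are of order $w(e)e^{-c|e-e'|}$ and decay exponentially away from $e$. Since $n'+n''$ is intertwined with $n$, we obtain
\begin{align*}
\cD_>(\rho-\zeta)&-\cY^*\cD_>(n'+n''+\nabla^*P''-\zeta)\cY\\
&=\cD_>(\rho-\zeta)-\cD_>(\rho-\zeta-\nabla^*X)-\tfrac12\sum\Gamma_{ee'}\cQ_{ee'}\\
&=\sum_e\big(B_e^*\widetilde F_e+\widetilde F_eB_e\big)+\cQ,\qquad\qquad \widetilde F=F-\tfrac12\Gamma X .
\end{align*}
The polynomial $\cQ$ consists of the terms $\Gamma_{ee'}\cQ_{ee'}$, the commutators $[B_e,\widetilde F_e]$ and their adjoints.
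As $B_e$ commutes with $Q$, the commutator $[B_e,\rho(f)]$ depends only on $\nabla f$. For $F_e$ this gradient is a row of $\Gamma$.
So $\cQ$ is quadratic of local size $R^{-3/4}$. It has no constant term, because the left side and the sum over $e$ both
have expectation zero in the empty state. By \eqref{B}, \eqref{GX} and Lemma~\ref{lem:poly}(ii), the long range error is at most
$$
C\al\big(R^{1/4}R^{9/8}+R\big)\Theta\le C\varepsilon\Theta .
$$

\noindent
{\bf Step 3: Comparison of $\Theta$ and $\bar\Theta$.}
Clearly $\sum p_\iota\av{\cK_w}_{\Psi_\iota}\le C\av{\cK_w+R^{-2}\cN_w}_\Psi$. The field $F''$ of the charge
$n'+n''+\nabla^*P''-\zeta$ obeys $F''_e\cY-\cY F_e=(\Gamma G)_e$, where $G_e=P''_e\cY-\cY P_e$. Since $G_e^*G_{e'}=X_eX_{e'}+\cQ_{ee'}$,
the bound \eqref{GX} also holds with $G$ in place of $X$. Both comparisons follow.
\end{proof}

\begin{lemma}[A priori bound]\label{lem:apriori}
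For $0\le\mu\le m$ and all $\Psi$ and $\zeta$,
$$
\Theta\le C+CR^{-1/2}\av{\cH(\zeta)-\mu Q-\ev}_\Psi .
$$
\end{lemma}

\begin{proof}
Call the last expectation $\mathsf E$; it is non-negative by \eqref{VWH}. Apply Lemma~\ref{lem:loc} with $\chi^2=w/2$, and use
\eqref{VWH} for each $\Psi_\iota$. We have $\av{H_0-\mu Q}_{\rm in}\ge c\av{\cK_w}-CR^{-2}\av{\cN_w}$.
By \eqref{I} and Lemma~\ref{lem:poly}(ii),
$$
\av{\cK_w}\le C\mathsf E+C\al R^{7/4}(\log R)\Theta=C\mathsf E+o(R^{1/2})\Theta .
$$
The quadratic form $\cD_>(f)-(8\pi)^{-1}\|\nabla v_>f\|_2^2$ is positive semidefinite. So the operators $\al F_e^2/8\pi$ can be taken
among the squares in Corollary~\ref{cor:field}, and
$$
\sum_ew(e)\av{F_e^2}\le C\al^{-1}\mathsf E+C\sum_ew(e)(\Gamma^2)_{ee}\le CR^{7/4}\mathsf E+CR^{9/4}.
$$
The two bounds together prove the lemma.
\end{proof}

\subsection{Undoing the vacuum correlations}

The term $\cC-\bar\cC$ in Lemma~\ref{lem:loc} is not small, and we eliminate it by a unitary. Let $\cC_*$ consist of
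those monomials of $\cC$ that involve a site in $|x|\le10R$. Define
$$
\cA=\cA_0-\cA_0^*,\qquad \cA_0=\int_0^\infty e^{tH_0}\cC_*e^{-tH_0}dt,\qquad \widehat\Psi=e^{\al\cA}\Psi .
$$
Then $[H_0,\cA]=-\cC_*-\cC_*^*$ and $[Q,\cA]=0$. The conjugation replaces $c$ by $e^{-tE}c$, and a contour shift gives
$|e^{-tE}(x)|\le Ce^{-mt/2-c|x|}$. So $\cA$ has local size $\log R$. Like those of $\cC$, the monomials of $\cA_0$ are products of one or two neutral pairs $b_xa_y$, and
the size bound remains true with a weight $e^{c|x-y|}$ for each pair. Therefore
\be\label{T}
[\rho(f),\cA]=\sum_e(\nabla f)_eT_e,\qquad\|T_e\|\le Cw(e)\log R .
\ee
In particular,
\be\label{pot}
\av{\rho(f)}_{\widehat\Psi}=\av{\rho(f)}_\Psi+o(1)\qquad\text{if }\ \sum_ew(e)|(\nabla f)_e|\le CR .
\ee

\begin{lemma}\label{lem:dress}
The numbers $\Theta(\Psi,\zeta)$ and $\Theta(\widehat\Psi,\zeta)$ are comparable. If $\chi$ is supported in $|x|\le10R$, then
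\be\label{key}
\av{\cH(\zeta)}_{\widehat\Psi}=\sum_\iota p_\iota\av{\cH(\zeta_\iota)}_{\widehat{\Psi_\iota}}
+\av{H_0+\al\,\dm\,\cN}_{\rm in}+\al\av\cI_\Psi+O(\varepsilon\Theta).
\ee
Here $p_\iota$, $\Psi_\iota$ and $\av\cdot_{\rm in}$ are obtained from $\Psi$.
\end{lemma}

\begin{proof}
Let $\Psi(t)=e^{t\al\cA}\Psi$ for $|t|\le1$. For any operator $O$ we have
$|\frac d{dt}\|O\Psi(t)\||\le\al\|[O,\cA]\Psi(t)\|$. Now $\|[c_x,\cA]\|\le C\log R$ and $[F_e,\cA]=(\Gamma T)_e$.
Since $\al^2R^3\log^2R\le R^{1/2}$, the values of $\Theta$ along the flow are comparable.

For the energy we compute
\begin{align*}
\frac d{dt}\av{\cH(\zeta)}_t&=-\al\av{\cC_*+\cC_*^*}_t+\al^2\av{[\cD_<(\rho),\cA]}_t+\frac{\al^2}2\sum_e\av{F_eT_e+T_eF_e}_t,\\
\frac d{dt}\,\al\av{\cC_*+\cC_*^*}_t&=\al^2\av{[\cC_*+\cC_*^*,\cA]}_t .
\end{align*}
The term with the sum over $e$ is at most $C\al^2R^{21/8}(\log R)\Theta$. The two commutators have local size $R^{1/2}\log R$.
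By Lemma~\ref{lem:poly}(i), they may be replaced by their constant terms with an error
$C\al^2R^{11/4}(\log R)\Theta=C\varepsilon^2(\log R)\Theta$. Integrating,
$$
\av{\cH(\zeta)}_{\widehat\Psi}=\av{\cH(\zeta)-\al\cC_*-\al\cC_*^*}_\Psi+e_*+O(\varepsilon\Theta),
$$
where the number $e_*$ depends neither on $\Psi$ nor on $\zeta$. Use this for $\Psi$ and for each $\Psi_\iota$, and apply
Lemma~\ref{lem:loc}. The number $e_*$ cancels. So do the terms with $\cC$, because $\cC_*-\bar\cC_*=\cC-\bar\cC$.
\end{proof}

\subsection{The lower bound}

Write a ground state of $\cH(\zeta)-\rho(W)-\mu Q$ as $\widehat\Psi$. Since $\cF\le0$, we may assume that its energy is
at most $\ev$. By \eqref{LT} and the weighted form of \eqref{Pbound},
$$
\av{\cH(\zeta)-\mu Q-\ev}_{\widehat\Psi}\le\av{\rho(W)}_{\widehat\Psi}\le R^{1/2}\big(\delta\,\Theta(\widehat\Psi,\zeta)+C_\delta\big).
$$
For small $\delta$, Lemma~\ref{lem:apriori} gives $\Theta\le C$. Take $\chi=1$ on $|x|\le2R$, with support in $|x|\le3R$.
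By \eqref{pot} and the decay of $\cU$, we have $\av{\rho(W)}_{\widehat\Psi}=\av{\rho(W)}_{\rm in}+o(1)$. The charge is the sum of the
inner and the outer charge. Hence \eqref{key}, \eqref{VWH} and \eqref{I} show that the energy is at least
$$
\ev+\av{H_0+\al\,\dm\,\cN-\rho(W)-\mu Q}_{\rm in}-o(1).
$$
The inner state is empty outside $|x|\le3R$, and on this set the periodic kernels converge to those of $\Z^3$.
As $\al\,\dm\,\cN\ge\epsilon Q$, part (a) follows.

\subsection{The upper bound}

{\bf Step 1: A hole in the vacuum.} Write the ground state of $\cH(0)$ in the sector $Q=0$ as $\widehat\Psi$. By
Lemma~\ref{lem:apriori}, $\Theta\le C$. Use \eqref{key} with $\chi=1$ on $|x|\le8R$. We get
$$
\sum_\iota p_\iota\av{\cH(\zeta_\iota)-\ev}_{\widehat{\Psi_\iota}}+m\av\cN_{\rm in}\le C\varepsilon ,
$$
and all terms are non-negative. So the inner copy is empty with probability at least $1/2$. The corresponding outer
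state $\Xi$ has charge zero, is empty in $|x|\le8R$, and satisfies
\be\label{Xi}
\Theta(\Xi,0)\le C,\qquad\av{\cH(0)}_{\widehat\Xi}\le\ev+C\varepsilon .
\ee

\noindent
{\bf Step 2: Filling the hole.} Now let $\Psi$ be the product state that equals $\omega$ in $|x|\le R$ and $\Xi$ outside. Our trial state
is $\widehat\Psi$, which has charge $N$. Take $\zeta=0$ and $\chi=1$ on $|x|\le2R$, with support in $|x|\le3R$. The inner state is then $\omega$, while
$\Psi_\iota=\Xi$ and $\zeta_\iota=-n^\iota$. Thus $\bar\Theta\le C+CR^{-9/4}\av{\cD(n)}_\omega\le C$, and $\Theta\le C$ by Lemma~\ref{lem:loc}.

We have $\av\cI_\Psi=\av{\wick{\cD_<(n)}}_\omega$ and $\cD_>(n)=\wick{\cD_>(n)}+\frac12v_>(0)\cN$, where $\al v_>(0)\av\cN_\omega=o(1)$.
From \eqref{key}, \eqref{pot} and \eqref{Xi},
$$
\av{\cH(0)-\rho(V_L)}_{\widehat\Psi}\le\ev+\cE(\omega)+\av{\rho(\Phi)}_{\widehat\Xi}+o(1),\qquad \Phi=\al v_>\av n_\omega-V_L .
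$$
The function $\Phi$ is the Coulomb potential of a charge in $|x|\le2R$ with bounded $\ell^1$ norm. Split it smoothly as
$\Phi_1+\Phi_2$, with $\Phi_1$ supported in $|x|\le6R$ and $\Phi_2$ in $|x|\ge4R$. Since $\Xi$ is empty in $|x|\le 8R$, \eqref{pot} gives
$\av{\rho(\Phi_1)}_{\widehat\Xi}=o(1)$. Moreover $\|\Phi_2\|_\infty+\|\nabla\Phi_2\|_2^2\le C/R$. Theorem~\ref{thm:VW} for $-\Phi_2$ and \eqref{Xi} give
$\av{\rho(\Phi_2)}_{\widehat\Xi}\le C\varepsilon+C/R$. This proves part (b). \qed

\section{The Scott region}\label{sec:Scott}

In this section we prove Theorem~\ref{thm:one}. We compare the lattice Dirac problem with the continuum
Schr\"odinger problem by exchanging the parts within distance $r$ of the nuclei. Lattice potentials are regarded as
functions on $\R^3$ that are constant on unit cells.

\subsection{Comparison with the Schr\"odinger operator}

Let $\sum_{k=0}^M\phi_k^2=1$ be a smooth partition of unity on the scale $r$. For $k\ge1$ the function $\phi_k$ is a translate of a
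fixed one, equal to one for $|x-R_k|\le r$ and to zero for $|x-R_k|\ge2r$. Set
$$
g_k=\inf_{-P_\downarrow\le\gamma\le P_\uparrow}\tr[h_{V_k+m}\phi_k\gamma\phi_k]-\inf_{0\le\gamma\le1}\tr[(h^c-V_k^c)\phi_k\gamma\phi_k].
$$
Let $\gamma_k$ and $\gamma_k^c$ be the matrices $\phi_k\gamma\phi_k$ at which the infima are attained up to $o(1)$, with non-positive energy.
By \eqref{Pbound}, \eqref{LT} and the Lieb-Thirring inequality, they have kinetic energy $O(r^{1/2})$ and particle number $O(r^{3/2})$.

Let $Y=\av d^{-1}$ for $|x|\le R$ and $Y=\al$ otherwise. We call two potentials $W$ and $W^c$ {\it matched} if
\begin{align*}
&|W|\le C\av d^{-1}+CR^{-1},\qquad|\nabla W|\le C\av d^{-2}&&\text{everywhere},\\
&|W-V_k|+|W^c-V_k^c|\le C\al^{2/3},\qquad|\nabla(W-V_k)|\le C\al&&\text{for }|x-R_k|\le3r,\\
&|W-W^c|\le CY/r&&\text{for }d\ge r/2,\\
&W,\,W^c\le-c\al&&\text{for }|x|\ge R .
\end{align*}
A density matrix of either kind is {\it tame} if its kinetic energy ($\av\cK$ on the lattice) and the integral of $Y$
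against its particle density are $O(R^{1/2})$. Note that $R^{1/2}/r=o(1)$.

\begin{lemma}\label{lem:surgery}
For matched potentials, $\cF(W+m)=\tr[h^c-W^c]_-+\sum_kg_k+o(1)$.
\end{lemma}

\begin{proof}
Density matrices with non-positive energy are tame, by \eqref{Pbound}, \eqref{LT} and the Lieb-Thirring inequality. We
show how to turn a tame matrix of one kind into a matrix of the other kind.

\medskip\noindent
{\bf Step 1: Localization.} By \eqref{LT}, or by the Lieb-Thirring inequality, the number of particles in $d\le3r$ is at most
\be\label{Nin}
Cr^{6/5}R^{3/10}=C\al^{-0.66}.
\ee
Hence the IMS error for the kinetic energy, which is $Cr^{-2}$ times this number, is $o(1)$. On the lattice,
$n(W)$ localizes exactly. The terms $(\nabla W)_eP_e$ with $d(e)\ge r/2$ contribute $O(r^{-1/2}R^{1/4})=o(1)$ both before and after the localization, and
the others change by an exponentially small amount. In the $k$-th piece we may replace $W$ by $V_k$, or $W^c$ by $V^c_k$. By \eqref{Nin} and
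\eqref{Pbound} this costs $C\al^{2/3-0.66}+C\al r^{3/2}R^{1/4}=o(1)$. So the energy of $\gamma$ is at least that of
$\gamma_0=\phi_0\gamma\phi_0$ plus the inner infima, minus $o(1)$.

\medskip\noindent
{\bf Step 2: From the continuum to the lattice.} Let $J$ be the operator of averaging over unit cells. It is a contraction,
and $J^*(E-m)J\le h^c$ by \eqref{disp} and Jensen's inequality. On each cell,
\be\label{cell}
0\le\int|u|^2-|Ju|^2\le C\int|\nabla u|^2 .
\ee
Since $|W|\le C/r$ on the support of $\gamma_0$, the matrix $J\gamma_0J^*$, placed in the upper components, has lattice energy at most
$\tr[(h^c-W^c)\gamma_0]+o(1)$. As $\|J\phi_0-\phi_0J\|\le C/r$, the matrix
\be\label{glue}
(1+C/r)^{-1}\Big(J\gamma_0J^*+\sum_{k\ge1}\gamma_k\Big)
\ee
satisfies the constraint in \eqref{F}; it can be approximated by finitely supported ones. The prefactor costs $O(R^{1/2}/r)$. This proves the inequality ``$\le$''.

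\medskip\noindent
{\bf Step 3: From the lattice to the continuum.} The lower block of $\gamma_0$ contributes positively, so we keep only the
upper block $\gamma_\uparrow$. It satisfies $0\le\gamma_\uparrow\le\phi_0^2$. Define $I:\ell^2(\Z^3)\to L^2(\R^3)$ by $\widehat{Iu}=\xi\widehat u$.
Here $\xi\ge0$ is smooth and supported near $0$. For a large constant $C_1$, it obeys $\xi\le1-C_1p^2$ on its support, with equality near $0$.
The multiplier $1-JI$ is $O(p^2)$, so by \eqref{disp}
$$
E-m\ge I^*h^cI+c|1-JI|^2 .
$$
By the Schwarz inequality,
$$
\Big|\sum W(|u|^2-|JIu|^2)\Big|\le c\|(1-JI)u\|^2+C\sum W^2(|u|^2+|JIu|^2).
$$
The kernel of $I$ decays faster than any power, so the region $d\le r/2$ is negligible. Elsewhere $W^2\le CY/r$. With \eqref{cell} we find
$$
\tr[(h^c-W^c)I\gamma_\uparrow I^*]\le\tr[(E-m-W)\gamma_\uparrow]+CR^{1/2}/r .
$$
Since $\|I\phi_0-\phi_0I\|\le C/r$, we can add the $\gamma_k^c$ as in \eqref{glue}. This proves ``$\ge$''.
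\end{proof}

We apply the lemma to a single nucleus and the pair $V_k-\epsilon$, $V_k^c-\epsilon$ with $\epsilon=2\kappa/R$.
Lemmas~\ref{lem:shift} and~\ref{lem:tail} below then give
\be\label{g}
g_k=\cF(V_k)+s(\kappa_k)+o(1).
\ee

\subsection{Proof of Theorem~\ref{thm:one}}

In our units the standard Thomas-Fermi estimates \cite{SS,SSS} read
$$
|\nabla^iW^\TF|\le Cd^{-i}\min\{d^{-1},\al^{-2}d^{-4}\}\quad(i=0,1),\qquad W^\TF\ge0,\qquad\rho^\TF=c\,(W^\TF)^{3/2}.
$$
So $U^\TF=V^c-W^\TF$ satisfies $U^\TF\le C\al^{2/3}$ and $|\nabla U^\TF|\le C\min\{\al d^{-1/2},d^{-2}\}$.

\medskip\noindent
{\bf Part (a).} Let $U=\theta_RJU^\TF+(1-\theta_R)V$. Then
$$
|U|\le C\al^{2/3},\qquad |\nabla U|\le C\min\{\al\av d^{-1/2},\av d^{-2}\}\le C\al^{2/3}\av d^{-1}.
$$
The walk $\Pi^{j_0}$ has range $j_0\ll r$ and mean displacement $O(R^{1/4})$. Hence
$|\Pi^{j_0}U-U|\le C\al^{2/3}R^{1/4}\av d^{-1}\le C(r\av d)^{-1}$. It follows that $W$ is admissible, and that
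$W-\epsilon$ and $\theta_RW^\TF-\epsilon$ are matched for $\epsilon=\al\,\dm$.

Since $\epsilon\ll\al^{2/3}$, Weyl's law shows that $h^c-W^\TF$ has at least $Z(1-o(1))$ eigenvalues below $-\epsilon$. Thus
$$
\tr[h^c-\theta_RW^\TF+\epsilon]_-\ge\tr[h^c-W^\TF+\epsilon]_-\ge\tr[h^c-W^\TF]_-+Z\al\,\dm-o(1).
$$
Let $U^c=U^\TF+(1-\theta_R)W^\TF$. The difference $U-JU^c$ is supported in $|x|\ge R/5$ and has gradient $O(d^{-3})$. By Jensen's inequality,
$$
\frac{\|\nabla U\|_2^2}{8\pi\al}\le\frac1{8\pi\al}\int|\nabla U^c|^2+\frac C{\al R^2}
=\al\cD^c(\rho^\TF)+O(\al^{-5}R^{-7})+o(1).
$$
Now (a) follows from Lemma~\ref{lem:surgery}, \eqref{g} and Theorem~\ref{thm:NR}.

\medskip\noindent
{\bf Part (b).} The Hartree energy of a continuum density matrix $\gamma$ with density $\rho_\gamma$ is
\begin{align*}
\cE^c(\gamma)&=\tr[(h^c-V^c)\gamma]+\al\cD^c(\rho_\gamma)\\
&=\tr[(h^c-W^\TF)\gamma]+\al\cD^c(\rho_\gamma-\rho^\TF)-\al\cD^c(\rho^\TF).
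\end{align*}
Let $\gamma$ belong to the Schr\"odinger ground state. Then $\tr h^c\gamma\le C\al^{-1/3}$, and the Lieb-Oxford \cite{LO} and
Lieb-Thirring inequalities give $\cE^c(\gamma)\le E^{\rm S}+o(1)$. By Theorem~\ref{thm:NR} this is equivalent to
\be\label{opt}
\tr[(h^c-W^\TF)\gamma]\le\tr[h^c-W^\TF]_-+o(1),\qquad\al\cD^c(\rho_\gamma-\rho^\TF)=o(1).
\ee
These properties persist for $\theta_R\gamma\theta_R$. For the first, the IMS formula and the Lieb-Thirring inequality bound the loss by
$CZR^{-2}+C\al^{-5}R^{-7}$. For the second, multiplication by $\theta_R^2$ is uniformly bounded on $\dot H^{-1}(\R^3)$, and
$\al\cD^c((1-\theta_R^2)\rho^\TF)=O(\al^{-5}R^{-7})$. Testing $\rho_\gamma-\rho^\TF$ against $\theta_R^2$ shows that the trace decreases by $o((R/\al)^{1/2})$. Now let
$$
\gamma^t=(1-\al^{0.335})\theta_R\gamma\theta_R+t\gamma',\qquad0\le t\le1,
$$
where $\gamma'$ fills the lowest Dirichlet modes of a cube of side $cR$ in $R/2<|x|<3R/4$. We choose $N'=\tr\gamma'$ so that
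$\tr\gamma^1=Z+\al^{-0.665}$. Then $N'=o((R/\al)^{1/2})$. The kinetic energy $CN'^{5/3}R^{-2}$ and the Coulomb energy
$C\al N'^2/R$ of $\gamma'$ are $o(1)$. Hence \eqref{opt} holds for all $\gamma^t$, and these matrices are tame.

Apply the construction \eqref{glue} to $\gamma^t$, with the matched pair $V-2\kappa/R$, $V^c-2\kappa/R$. By \eqref{Nin} and \eqref{cell} it
changes the trace by $O(\al^{-0.66})=o(R)$. Since $\tr\gamma^0\le Z-c\al^{-0.665}$, there is a $t$ for which the resulting
lattice matrix $\widetilde\gamma$ has trace exactly $Z$. For this $t$,
$$
\tr[h_{V+m}\widetilde\gamma]\le\tr[(h^c-V^c)\gamma^t]+\sum_kg_k+o(1).
$$
Let $\widetilde n$ be the charge density of $\widetilde\gamma$. Its outer part lies between $0$ and $J\rho_{\gamma^t}$. Its inner part is bounded and has $\ell^1$ norm $O(r^{3/2})$.
The Coulomb potential of $\al\rho_{\gamma^t}$ is at most $C\al(Z\tr h^c\gamma^t)^{1/2}\le C\al^{2/3}$. Consequently
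$$
\al\cD(\widetilde n)\le\al\cD^c(\rho_{\gamma^t})+C\al\iint\frac{\rho_{\gamma^t}(x)\rho_{\gamma^t}(y)}{|x-y|^2}\,dx\,dy+C\al^{2/3}r^{3/2}+C\al r^{5/2}.
$$
The double integral is at most $C\|\rho_{\gamma^t}\|_{3/2}^2\le CZ^{1/3}\tr h^c\gamma^t$. So the last three terms are $o(1)$.

We apply Lieb's variational principle \cite{L} to $P_\downarrow+\widetilde\gamma$ on the sites $|x|\le R$. It gives a state $\omega$ of charge $Z$
with this one-body matrix, in which a non-negative pair interaction is no larger than in the quasi-free state. In the quasi-free state
$\av{\wick{n_xn_y}}=\widetilde n(x)\widetilde n(y)-{\rm tr}\,|\widetilde\gamma(x,y)|^2$. Hence $\av{\wick{\cD(n)}}_\omega\le\cD(\widetilde n)$.
Also $\av\cN_\omega\le Z+2\av\cK_\omega=Z+O(R^{1/2})$. Thus $\omega$ is admissible, and (b) follows from \eqref{g}.

\medskip\noindent
{\bf Part (c).} Let $W=(1-R^{-1/2})^{-1}\theta_RV$. By $H_0\ge m\cN$ and \eqref{Pbound}, a state with $\av{H_0-\rho(W)}\le0$ has $\av\cN\le C$.
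Localize it as in Step 1 above. The error is $o(1)$ and the outer piece has energy at least $-o(1)$.
On $|x-R_k|\le3r$, both the supremum of $|W-V_k|$ and the $\ell^2$ norm of $\nabla(W-V_k)$ are $o(1)$. This gives the lower bound.

For the upper bound fix a box $\Lambda$. Around each nucleus place the Slater determinant that minimizes $\av{H_0-\rho(V_k)}$ among states
that are empty outside $R_k+\Lambda$. The product state is admissible, and $\cE(\omega)$ tends to the sum of these minima as $\al\to0$.
Then let $\Lambda$ increase slowly to $\Z^3$. If $\lambda_1>0$, the norm convergence in the proof of Lemma~\ref{lem:shift} shows that the minimizer has charge zero for large $\Lambda$. \qed

\section{The Scott function and its continuum limit}

Here we consider one nucleus at the origin and write $V=V_\kappa$. Let $q^{\rm S}(\epsilon)$ be the number of $\lambda_j^{\rm S}$ below $-\epsilon$.
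For a quadratic form, $n_+$ and $n_-$ denote the maximal dimensions of subspaces on which it is positive and negative.

\begin{lemma}\label{lem:shift}
For $0\le\mu<m$ we have $\cF(V+\mu)=\cF(V)-\int_0^\mu q(t)\,dt=\cF(V)+\sum_j[\lambda_j-\mu]_-$.
\end{lemma}

\begin{proof}
Restrict \eqref{F} to a box $\Lambda$, and let the superscript $\Lambda$ denote compression to it. The minimum is
$\tr[h_V^\Lambda-\mu]_--\tr P_\downarrow(h_V^\Lambda-\mu)$. Its derivative in $\mu$ is $-q_\Lambda(\mu)$, where
$q_\Lambda(\mu)=n_-(h_V^\Lambda-\mu)-2|\Lambda|$ is the charge of the minimizer. By the Birman-Schwinger principle $q_\Lambda(\mu)$ counts the eigenvalues above one of
$V^{1/2}\cU1_\Lambda(\beta E^\Lambda-\mu)^{-1}1_\Lambda\cU^*V^{1/2}$. The two blocks of $\beta E-\mu$ are definite, so the inverse converges
strongly as $\Lambda\uparrow\Z^3$. Since $V^{1/2}$ is compact, the whole operator converges in norm. Thus $q_\Lambda\to q$ almost
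everywhere and locally boundedly.
\end{proof}

\begin{lemma}[Weakly bound levels]\label{lem:tail}
For $0<\epsilon_0\le1$,
\be\label{tail}
\int_0^{\epsilon_0}\big|q(m-m\epsilon)-q^{\rm S}(m\epsilon)\big|\,d\epsilon\le C\epsilon_0^{1/2}.
\ee
If $\eta=\eta^{m,r_0}$ with $r_0$ fixed, then $C$ is uniform as $m\to0$. The series \eqref{s} converges absolutely, and
with $q=0$ on negative arguments,
\be\label{sint}
s(\kappa)=\int_0^\infty\big(q^{\rm S}(\epsilon)-q(m-\epsilon)\big)\,d\epsilon .
\ee
\end{lemma}

\begin{proof}
The last two statements follow from \eqref{tail}, since $\sum|\lambda_j-m-\lambda_j^{\rm S}|$ is the integral of the modulus of the integrand in \eqref{sint}.
To prove \eqref{tail}, rescale so that the mass is one and the lattice is $m\Z^3$. Then $0<V\le C$ and
$|V^{-1}-|x|/\kappa|\le C$, with the stated uniformity, and
$$
q=n_+\big((D-1+\epsilon)^{-1}-V^{-1}\big).
$$
Let $\xi(p)$ be a smooth cutoff, equal to one near $0$ and supported in $|p|\le\min\{1,1/m\}$, such that $\bar\xi=(1-\xi^2)^{1/2}$ is smooth. Define
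$A:\ell^2(m\Z^3;\C^4)\to L^2(\R^3;\C^2)$ by $\widehat{Au}=\xi P_\uparrow\cU^*\widehat u$, and let $G=(h^c+\epsilon)^{-1}$.
By \eqref{disp}, $(D-1+\epsilon)^{-1}-A^*GA$ is a multiplier bounded by $C(1+|p|)^{-1}$. Moreover $AA^*=\xi^2$, and
$\|Af-fA\|\le C\,{\rm Lip}(f)$ by Schur's test.

For a lower bound on $q$ we use trial functions in the range of $A^*$. We have $\xi^2G\xi^2\ge G-C$ and
$A|x|A^*=|x|-\bar\xi|x|\bar\xi+O(1)\le|x|+C$. Therefore
$$
q\ge n_+(G-|x|/\kappa-C)=n_-\big(h^c+\epsilon-(|x|/\kappa+C)^{-1}\big).
$$

For an upper bound choose $c_0>0$ with $V^{-1}\ge3c_0$, and let $f=\max\{|x|/\kappa-K,c_0\}$ with $K$ large. Then $f_1=V^{-1}-f\ge2c_0$, and $f_1\ge K-C$
outside a ball. Let $B=(1-A^*A)^{1/2}$; the symbol of $B-1$ is smooth and supported in $|p|\le1$. The IMS formula reads
$$
f=A^*fA+BfB+{\rm Re}\big(A^*(Af-fA)+(B-1)[B,f]\big).
$$
By the Schwarz inequality there is a $C_1$, independent of $K$, such that with $P={\bf 1}(|p|\le C_1)$,
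$$
(D-1+\epsilon)^{-1}-V^{-1}\le A^*(G-f)A+(c_0+C_1P-f_1).
$$
For large $K$ we have $C_1P(f_1-c_0)^{-1}P\le\frac12+CP1_{\rm ball}P$, and the last operator has bounded trace. So $n_+(c_0+C_1P-f_1)\le C$, and
$q\le n_-(h^c+\epsilon-f^{-1})+C$.

Both comparison potentials are radial, at most $C/|x|$, and within $C|x|^{-2}$ of $\kappa/|x|$. Each angular momentum $\ell$
therefore contributes at most $C\epsilon^{-1/2}$ eigenvalues. For $\ell\ge\ell_0$, the explicit spectrum of $h^c-\kappa/|x|\pm C|x|^{-2}$ shows that the eigenvalue
with principal quantum number $j$ lies within $Cj^{-3}\ell^{-1}$ of the hydrogenic one. After summing over $\ell<j$ with multiplicities, the $j$-th shell contributes at most
$Cj^{-2}$ to \eqref{tail}. Only $j\ge c\epsilon_0^{-1/2}$ occur, and \eqref{tail} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Keep the rescaled units. As $m\to0$, $V$ converges uniformly to the Coulomb potential $V^{r_0}$ of the charge $\kappa r_0^{-3}\eta_0(x/r_0)$.
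The symbol of $(D-\mu)^{-1}$ converges locally uniformly to the continuum one. Both $V$ and this symbol are uniformly small at infinity.
If they are truncated, the kernel of the Birman-Schwinger operator, viewed as a step function, converges in $L^2$. Hence the
untruncated operators converge in norm, and $q$ converges almost everywhere to its continuum analogue. By \eqref{tail} and \eqref{sint},
$$
\frac{s(\kappa)}m\to\sum_j\big(\lambda_j(r_0)-1-\lambda_j^{\rm S}\big),
$$
where $\lambda_j(r_0)$ are the eigenvalues of the continuum Dirac operator with potential $-V^{r_0}$, and all masses equal one.

By Newton's theorem $V^{r_0}$ increases as $r_0\downarrow0$, and it lies between $\kappa|x|^{-1}{\bf 1}(|x|\ge Cr_0)$ and $\kappa/|x|$. For $\kappa<1$
the eigenvalues are positive and monotone in such potentials, by the min-max principle of \cite{DES}. The operators with the truncated Coulomb potential converge in the norm
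resolvent sense to the distinguished Dirac-Coulomb operator \cite[Theorem~1]{ELS}. So $\lambda_j(r_0)$ decreases to the value given by Sommerfeld's formula.
Monotone convergence completes the proof.
\end{proof}

\section{Proof of the vacuum inequality}\label{sec:VW}

\begin{proof}[Proof of Theorem~\ref{thm:VW}]
Let $m'=m-\|\Phi\|_\infty$ and $g=\|\nabla\Phi\|_2$. All spaces in this proof are finite dimensional.

\medskip\noindent
{\bf Step 1: Gaussian representation.} We use Trotter's formula and the identity $e^{-\tau X^2}=\mathbb E\,e^{i\sqrt{2\tau}\,\mathsf gX}$, where $\mathsf g$ is a
standard Gaussian variable. They express $e^{-T(K+\rho(\Phi))}$ as a limit of averages $\mathbb E[\mathsf z\,\mathcal G_\Phi]$, where
$$
\mathcal G_\Phi=\prod_le^{-\tau(\psi^*D\psi+\rho(\Phi))}e^{i\rho(\vartheta_l)} .
$$
The $\vartheta_l$ are real random functions whose law depends only on the $f_j$. The factor $\mathsf z$ has modulus one, and $\mathsf z=1$ if all $t_j=0$.
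Fix the $\vartheta_l$. Up to the scalar coming from the $-2$ in $\rho_x$, the operator $\mathcal G_\Phi$ is the second quantization of the propagator $G$ over $[0,T]$ of
$$
\dot u_+=-(\sm+\Phi)u_+-\sfs u_-,\qquad\dot u_-=-\sfs u_++(\sm-\Phi)u_- ,
$$
interrupted by the jumps $u\mapsto e^{i\vartheta_l}u$.

\medskip\noindent
{\bf Step 2: Exponential dichotomy.} The jumps preserve $\|u_\pm\|$. Between them,
\be\label{cone}
\frac d{dt}\big(\|u_+\|^2-\|u_-\|^2\big)\le-2m'\|u\|^2 .
\ee
Since $\|\sfs\|\le\sqrt3$ and $m'\ge m/2$, the function $\|u_+\|^2-(1-c)\|u_-\|^2$ is also non-increasing if $c$ is small. The solutions with $u_+(0)=0$ therefore form a graph
$u_+=X(t)u_-$ with $\|X\|^2\le1-c$. It obeys $X(0)=0$ and
\be\label{ric}
\dot X=-\sfs-\sm X-X\sm+X\sfs X-[\Phi,X],
\ee
and $X$ is conjugated by $e^{i\vartheta_l}$ at the jumps.

On the graph, $u_-$ evolves by the propagator $B(t,s)$ generated by $\sm-\Phi-\sfs X$. For a general solution, $u_+-Xu_-$ evolves by
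the propagator $A(t,s)$ generated by $-(\sm+\Phi-X\sfs)$. Both include the jumps. We claim
\be\label{AB}
\|A(t,s)\|+\|B(t,s)^{-1}\|\le Ce^{-m'(t-s)},\qquad s\le t .
\ee
For $B$ this follows from \eqref{cone}, because $\|u_-\|^2-\|u_+\|^2$ is comparable with $\|u_-\|^2$ on the graph. For $A$ take any solution with $u_-(t)=0$.
By \eqref{cone}, $\|u_-(s)\|\le\|u_+(s)\|$ and $\|u_+(t)\|\le e^{-m'(t-s)}\|u_+(s)\|$. The first inequality gives $\|u_+(s)\|\le C\|(u_+-Xu_-)(s)\|$, and \eqref{AB} follows.

With $A=A(T,0)$ and $B=B(T,0)$ we have
$$
G=\begin{pmatrix}1&X(T)\\0&1\end{pmatrix}\begin{pmatrix}A&0\\0&B\end{pmatrix}\begin{pmatrix}1&0\\X'&1\end{pmatrix}.
$$
Here $\|X'\|\le1$, because $u_-(0)=-X'u_+(0)$ describes the solutions with $u_-(T)=0$. The sector $Q=N$ is the exterior power of degree
$2L^3+N$. On it, the middle factor has norm at most $\max_{k-l=N}\|A\|^k\|B^{-1}\|^l|\det B|$. By Liouville's formula, $\det B$ times the scalar from Step~1 is
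$$
\mathcal Z_\Phi=\exp\int_0^T\tr(\sm-\sfs X(t))\,dt .
$$
Thus, with a constant $C_L$ independent of $T$, $\tau$ and the $\vartheta_l$,
\be\label{GN}
\big\|\mathcal G_\Phi|_{Q=N}\big\|\le C_Le^{-m'|N|T}|\mathcal Z_\Phi| .
\ee
Moreover $\mathcal Z_\Phi=\av{\Omega,\mathcal G_\Phi\Omega}$, where $\Omega$ is the state of charge zero in which exactly the lower components of $\psi$ are occupied.
For $\Phi=0$ the solution of \eqref{ric} is self-adjoint, so $\mathcal Z_0>0$.

\medskip\noindent
{\bf Step 3: Dependence on $\Phi$.} Let $X_z$ solve \eqref{ric} with $z\Phi$ in place of $\Phi$, where $-1\le z\le1$. Then $X_{-z}=X_z^*$, so
${\rm Re}\tr(\sfs X_z)$ is even in $z$. The linearization of \eqref{ric} with source $S$ and zero initial value has the solution
$\int_0^tA(t,s)S(s)B(t,s)^{-1}ds$. By \eqref{AB} it is bounded by $C\sup_s\|S(s)\|$ in every Schatten norm.

The derivations $\partial_z$ and $\delta=[\Phi,\cdot\,]$ commute with each other and with the jumps, and we apply them to \eqref{ric}. The operators
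$\sm$ and $\sfs$ connect only nearest neighbors. So $\delta(\sm)$ and $\delta(\sfs)$ have Hilbert-Schmidt norm $O(g)$, while $\delta^2(\sm)$ and $\delta^2(\sfs)$ have trace norm $O(g^2)$.
We obtain in turn:
\begin{itemize}
\item $\delta X$ has a source linear in $\delta(\sm)$ and $\delta(\sfs)$, and $\partial_zX$ has the source $-\delta X$. Both have Hilbert-Schmidt norm $O(g)$.
\item The sources for $\delta^2X$, $\delta\partial_zX$ and $\partial_z^2X$ contain products with two of these Hilbert-Schmidt factors. Their remaining
terms are linear in $\delta^2(\sm)$ and $\delta^2(\sfs)$, in $\delta^2X$, and in $\delta\partial_zX$, respectively. So all three have trace norm $O(g^2)$.
\end{itemize}
Taylor's formula now gives $|\mathcal Z_\Phi|\le e^{CTg^2}\mathcal Z_0$. We insert this in \eqref{GN}, average, and take the Trotter limit:
$$
\big\|e^{-T(K+\rho(\Phi))}|_{Q=N}\big\|\le C_Le^{(Cg^2-m'|N|)T}\av{\Omega,e^{-TK_0}\Omega}\le C_Le^{(Cg^2-m'|N|-e_0)T}.
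$$
Letting $T\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
The operator $K'=K-\sum w_j(\rho(f_j)-t_j)^2$ has the same form as $K$, so $K'\ge e_0'+m|Q|$. Let $\Psi$ be a ground state of $K_0'$ in the sector $Q=0$. Then
$e_0\le e_0'+\sum w_j\av{\rho(f_j)^2}_\Psi$. It remains to bound $\av{X^2}_\Psi$ for $X=\rho(f)$.

For small real $t$, Theorem~\ref{thm:VW} gives
$K_0'-e_0'+tX\ge-Ct^2\|\nabla f\|_2^2$. Evaluate this on $(1-tX)\Psi$. The terms of order $t$ show that $\av X_\Psi=0$. Those of order $t^2$ give
$$
2\av{X^2}_\Psi\le\tfrac12\av{[X,[K_0',X]]}_\Psi+C\|\nabla f\|_2^2 .
$$
The double commutator equals $\psi^*[f,[D,f]]\psi$. Its norm is at most the trace norm of $[f,[D,f]]$, which is $O(\|\nabla f\|_2^2)$.
\end{proof}

\end{document}
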